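\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, mathtools}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tp}{\mathsf T}
\newcommand{\eps}{\epsilon}

\title[Property $\Gamma$ and divisibility of the unit]{Uniform property $\Gamma$ and divisibility of the unit}
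\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a nuclear C$^*$-algebra has uniform property $\Gamma$ if and only if its uniform tracial sequence algebra contains a unital copy of every matrix algebra. No approximate centrality, comparison or dimension hypothesis is needed. In particular, a separable W$^*$-bundle whose fibres are the hyperfinite II$_1$ factor $\R$ is trivial if and only if it contains a unital copy of $\R$. On the other hand, approximately central projections of trace $1/k$ do not imply uniform property $\Gamma$, which answers a question recorded by Evington and Schafhauser.
\end{abstract}
\maketitle

\section{Introduction}

A decisive step in Connes' proof that injective II$_1$ factors are hyperfinite is that they have property $\Gamma$ (\cite{Co76}). For a nuclear C$^*$-algebra $A$, this produces central sequences for one trace at a time. Much of the recent structure theory of nuclear C$^*$-algebras depends on producing them for all traces at once.

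Suppose that the set $T(A)$ of tracial states is non-empty and compact. Let $A^\infty$ be the algebra of bounded sequences in $A$ modulo those whose $2$-norms tend to zero uniformly on $T(A)$. \emph{Uniform property $\Gamma$}, from \cite{CETWW}, asks that for each $k\in\N$ and each separable $S\subseteq A$ there be projections $p_1,\dots,p_k\in A^\infty\cap S'$ with sum $1$ and
\begin{equation}\label{eq:gamma}
 \tau(ap_j)=\frac1k\tau(a),\qquad a\in S,
\end{equation}
for every limit trace $\tau$. If instead each $A^\infty\cap S'$ contains a unital copy of every matrix algebra, $A$ is called \emph{uniformly McDuff}.

Simple non-elementary nuclear C$^*$-algebras have both properties when $\partial_eT(A)$ is compact and finite dimensional (\cite{KR14,Sa12,TWW15}). For such boundaries, Evington and Schafhauser showed that uniform property $\Gamma$ can be tested one extremal trace at a time, even without nuclearity (\cite{ES}). It was asked in \cite{CETW} whether any restriction on the traces is needed in the simple nuclear case, and Toms has now shown that uniform property $\Gamma$ can fail there (\cite{To26}). This leaves the problem of identifying what can go wrong.

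Several sufficient conditions are known which do not restrict $T(A)$. For simple algebras of locally finite nuclear dimension, tracial divisibility of all positive elements is enough (\cite{Wi12} and \cite[Section~5]{CETW}). So is stable rank one together with a tracial form of locally finite nuclear dimension (\cite{Va26}), and so is subquadratic dimension growth (\cite{KT26}). The recent solutions of the Toms--Winter conjecture (\cite{OAI}, and \cite{EHSSTW} with \cite{Th26}) dispense with internal approximations. For unital separable simple infinite dimensional nuclear algebras, \cite{OAI} obtains uniform property $\Gamma$ from real rank zero of the uniform tracial ultrapower. In \cite{EHSSTW} it is obtained from real rank zero and classification of projections in an amenable tracially complete algebra.

Each of these conditions constrains every element of the algebra. Our main result is that only the unit matters. We write $\precsim$ for Cuntz subequivalence and $d_\tau(e)=\lim_m\tau(e^{1/m})$.

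\begin{theorem}\label{thm:main}
Let $A$ be a nuclear $C^*$-algebra with $T(A)$ non-empty and compact. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $A$ has uniform property $\Gamma$;
\item $A$ is uniformly McDuff;
\item for every $n\in\N$ there is a unital embedding $M_n\to A^\infty$;
\item there is $L<\infty$ such that, for infinitely many $n\in\N$, some positive $e\in A^\infty$ satisfies $1\precsim e^{\oplus n}$ and $d_\tau(e)\le L/n$ for all limit traces $\tau$.
\end{enumerate}
\end{theorem}

For separable $A$, the equivalence of (i) and (ii) is in \cite{CETW}. What is new is that (iii) and (iv) imply them. These two conditions involve no commutation, so they pass from a unital subalgebra to the whole algebra, and they are often visible by inspection.

\begin{corollary}\label{cor:main}
A unital nuclear $C^*$-algebra $A$ with $T(A)\neq\emptyset$ has uniform property $\Gamma$ in each of the following cases:
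\begin{enumerate}[\rm(a)]
\item some unital $C^*$-algebra with uniform property $\Gamma$, such as the Jiang--Su algebra $\Z$, has a unital $^*$-homomorphism into $A$;
\item $A$ has no finite dimensional representations and is a unital inductive limit of finite direct sums of algebras of the form $M_n(C(Y))$, with arbitrary compact spaces and connecting maps;
\item $A$ is simple, infinite dimensional, and has finite radius of comparison.
\end{enumerate}
\end{corollary}

By (a), the dimension hypothesis of \cite{ES} need only hold for some unital subalgebra of a nuclear algebra, provided the fibres of that subalgebra have property $\Gamma$. Part (c) uses Thiel's theorem on ranks from \cite{Th26}. No other proof in this paper relies on the 2026 preprints mentioned above.

The same argument applies to W$^*$-bundles. Ozawa asked in \cite{Oz13} whether a separable W$^*$-bundle all of whose fibres are the hyperfinite II$_1$ factor $\R$ is trivial, and he characterised triviality by central sequences. We can remove the central sequences from his characterisation.

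\begin{theorem}\label{thm:bundle}
Let $\M$ be a $\|\cdot\|_{2,\rm u}$-separable $W^*$-bundle all of whose fibres are isomorphic to $\R$. Then $\M$ is trivial if and only if $\R$ embeds unitally into $\M$, if and only if every matrix algebra embeds unitally into $\M^\infty$.
\end{theorem}

The main step of the proof needs only exactness. An exact algebra may have no non-trivial central sequences, but divisibility of its unit still gives $A^\infty$ the comparison theory of a finite von Neumann algebra. Results of this kind have been proved assuming complemented partitions of unity (\cite{TC,ET26}) or strict comparison in $A$ (\cite{EHSSTW}).

\begin{theorem}\label{thm:exact}
Let $A$ be a unital exact $C^*$-algebra with $T(A)\ne\emptyset$ which satisfies condition {\rm(iv)} of Theorem~\ref{thm:main}. Then:
\begin{enumerate}[\rm(a)]
\item $A^\infty$ has real rank zero and stable rank one;
\item projections $p,q\in A^\infty$ satisfy $p\precsim q$ if and only if $\tau(p)\le\tau(q)$ for all limit traces $\tau$;
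\item $T(A^\infty)$ is the closed convex hull of the limit traces.
\end{enumerate}
\end{theorem}

Exactness cannot be dropped from Theorem~\ref{thm:exact}, and it cannot replace nuclearity in Theorem~\ref{thm:main} (Remarks~\ref{rem:nuclear} and~\ref{rem:exact}). Matrix algebras are also essential. In \cite[Footnote~1]{ES} it is left open whether \eqref{eq:gamma} can be weakened to $\tau(p_j)=1/k$, as it can when $\partial_eT(A)$ is compact (\cite[Corollary~3.2]{CETW}). An Euler class construction in the manner of Villadsen (\cite{Vi99}) and Toms (\cite{To26}) shows that it cannot.

\begin{theorem}\label{thm:example}
There is a simple separable unital AH algebra $A$ without uniform property $\Gamma$ such that, for every $k\in\N$, there are projections $p_1,\dots,p_k\in A^\infty\cap A'$ with sum $1$ and $\tau(p_j)=1/k$ for all limit traces $\tau$.
\end{theorem}

The central point in the proof of Theorem~\ref{thm:main} is to transfer divisibility from the unit to an arbitrary positive element $x$. We look for an element of small rank whose overlap with $x$ is bounded below in every trace. A small projection in one matrix algebra will not do, since it may be orthogonal to $x$ in some trace. We therefore divide the unit twice. The first division writes $x$ as a $k\times k$ matrix over a small corner. The second, much finer, division supplies a matrix model of a free group. The two divisions may be in any relative position, but exactness and the strong convergence theorem of Haagerup and Thorbj{\o}rnsen (\cite{HT05}) give an operator norm estimate which is blind to that position, and hence to the trace. The use of random matrices against exact coefficients is modelled on \cite{HT99}.

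A minimality argument turns these small elements into real rank zero of $A^\infty$. The passage from there to property $\Gamma$ was first made in \cite{OAI} and \cite{EHSSTW}, under the hypotheses recalled above. We include a short proof, by a central limit argument, in the generality required here. Section~\ref{sec:prelim} contains preliminaries. Theorems~\ref{thm:main}, \ref{thm:bundle} and~\ref{thm:exact} are proved in Section~\ref{sec:main}, and the examples are in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sequence algebras}

To treat C$^*$-algebras and W$^*$-bundles together, we work with a \emph{pair} $(A,X)$, consisting of a unital C$^*$-algebra $A$ and a non-empty compact convex set $X\subseteq T(A)$. We call the pair \emph{amenable} if $\pi_\tau(A)''$ is injective for every $\tau\in X$, where $\pi_\tau$ is the GNS representation. This holds whenever $A$ is nuclear.

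Put $\|a\|_{2,\tau}=\tau(a^*a)^{1/2}$ and
\begin{equation}
 A^\infty=\ell^\infty(A)\big/\big\{(a_j)_j:\lim_{j}\sup_{\tau\in X}\|a_j\|_{2,\tau}=0\big\}.
\end{equation}
Elements of $A$ are viewed in $A^\infty$ as constant sequences. The set $X^\infty$ of \emph{limit traces} consists of the traces $(a_j)_j\mapsto\lim_{j\to\mathcal U}\tau_j(a_j)$, where $\tau_j\in X$ and $\mathcal U$ is a free ultrafilter. Each restricts on $A$ to an element of $X$. For a bounded sequence of self-adjoint elements representing $a\in A^\infty$,
\begin{equation}\label{eq:limsup}
 \sup_{\tau\in X^\infty}\tau(a)=\limsup_{j\to\infty}\sup_{\tau\in X}\tau(a_j).
\end{equation}
In particular, $X^\infty$ is a faithful family of traces on $A^\infty$.

If $A$ is not unital but $T(A)$ is compact and non-empty, we use the unitisation of $A$ with $X=T(A)$. By Dini's theorem, an approximate unit of $A$ tends to $1$ uniformly on $T(A)$, so this does not change $A^\infty$.

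The following is a form of Kirchberg's $\eps$-test (cf.\ \cite[Lemma~3.1]{KR14}). It covers algebraic relations, since $P=0$ is equivalent to $\tau(P^*P)=0$ for all $\tau\in X^\infty$.

\begin{lemma}\label{lem:diag}
Let $P_1,P_2,\dots$ be $^*$-polynomials in a fixed finite set of non-commuting variables, with coefficients in $A^\infty$. Suppose that for every $l$ some tuple $x^{(l)}$ of contractions in $A^\infty$ satisfies $|\tau(P_i(x^{(l)}))|\le1/l$ for all $i\le l$ and $\tau\in X^\infty$. Then some tuple $x$ of contractions satisfies $\tau(P_i(x))=0$ for all $i$ and all $\tau\in X^\infty$.
\end{lemma}

\begin{proof}
Fix representing sequences for the coefficients, and contractive ones for the $x^{(l)}$. By \eqref{eq:limsup} there are $N_1<N_2<\cdots$ such that, in every coordinate $j\ge N_l$, the tuple $x^{(l)}_j$ satisfies the first $l$ conditions to within $2/l$ on $X$. Put $x_j=x_j^{(l)}$ for $N_l\le j<N_{l+1}$.
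\end{proof}

\subsection{Property \texorpdfstring{$\Gamma$}{Gamma} and coarse divisibility}

Property $\Gamma$ and the McDuff property are defined for a pair as in the introduction, using the traces in $X^\infty$. We give a name to condition (iv) of Theorem~\ref{thm:main}. It is a tracial relative of the divisibility properties of \cite{RR13}.

\begin{definition}\label{def:cd}
The pair $(A,X)$ is \emph{coarsely divisible} if there are $L<\infty$ and an infinite set $I\subseteq\N$ such that for each $n\in I$ there is a positive $e\in A^\infty$ with $1\precsim e^{\oplus n}$ and $d_\tau(e)\le L/n$ for all $\tau\in X^\infty$.
\end{definition}

For such an $e$ there are $\eta>0$ and $y_1,\dots,y_n\in A^\infty(e-\eta)_+^{1/2}$ with $\sum_iy_iy_i^*=1$. The positive contraction $h=\min(e/\eta,1)$ then satisfies
\begin{equation}\label{eq:cd}
 y_ih=y_i\quad\text{and}\quad\tau(h)\le L/n,\qquad\tau\in X^\infty.
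\end{equation}

\begin{lemma}\label{lem:lift}
Suppose $(A,X)$ is coarsely divisible, with $L$ and $I$ as above. For $n\in I$ and $\eps>0$ there are $y_1,\dots,y_n\in A$ and a positive contraction $h\in A$ such that, for all $\tau\in X$,
\begin{equation}\label{eq:lift}
 \sum_iy_iy_i^*\le1,\quad \tau\Big(\sum_iy_iy_i^*\Big)\ge1-\eps,\quad y_ih=y_i,\quad \tau(h)\le\frac{3L}n.
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{eq:cd}, lift the row $(y_1,\dots,y_n)$ to contractive rows $(y_{1,j},\dots,y_{n,j})$ and lift $h$ to positive contractions $h_j$. The sequence $(y_{i,j}(2h_j-1)_+)_j$ still represents $y_i$. So $y_{i,j}(2h_j-1)_+$ and $\min(2h_j,1)$ satisfy \eqref{eq:lift} for large $j$.
\end{proof}

\subsection{Order zero maps and averaging over traces}

By \emph{weights} we mean finitely many positive rational numbers $t_\alpha$ with sum $1$. The next lemma is the Hahn--Banach argument used in \cite{Oz13} and \cite{CETWW}.

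\begin{lemma}\label{lem:minimax}
Let $\mathcal C$ be a set of continuous affine real functions on a non-empty compact convex set $X$, and let $r\in\mathbb R$. If for each $\tau\in X$ there is $f\in\mathcal C$ with $f(\tau)<r$, then there are $f_\alpha\in\mathcal C$ and weights $t_\alpha$ with $\sum_\alpha t_\alpha f_\alpha<r$ on $X$.
\end{lemma}

\begin{proof}
Suppose the convex hull of $\mathcal C$ misses the open convex set $\{g\in C(X,\mathbb R):g<r\}$. Separation gives a probability measure against which every $f\in\mathcal C$ has integral at least $r$, and its barycentre contradicts the hypothesis. Since the inequality obtained is strict, the coefficients may be taken rational.
\end{proof}

Order zero maps are always completely positive and contractive (c.p.c.). If $Q$ is a finite dimensional C$^*$-algebra and $\psi\colon Q\to B$ has order zero, there is a $^*$-homomorphism $\hat\psi\colon Q\to B^{**}$ with $\psi(y)=\hat\psi(y)\psi(1)=\psi(1)\hat\psi(y)$ (\cite{WZ09}). Moreover, for $\tau\in T(B)$, every $^*$-homomorphism $Q\to\pi_\tau(B)''$ is a pointwise $\|\cdot\|_{2,\tau}$-limit of maps $\pi_\tau\circ\psi$ with $\psi\colon Q\to B$ of order zero. This combines \cite[Lemma~1.1]{HKW12} with projectivity of the cone over $Q$ (\cite{Lo93}).

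We first record the easy direction of Theorem~\ref{thm:main}, which needs no amenability (cf.\ \cite{CETW,TC}).

\begin{lemma}\label{lem:easy}
Let $B$ be a $C^*$-algebra with $T(B)$ non-empty and compact. If $B$ has uniform property $\Gamma$, then every $M_n$ embeds unitally into $B^\infty$.
\end{lemma}

\begin{proof}
A surjection $\pi\colon B\to M_d$ would induce $B^\infty\to M_d$ by taking an ultralimit. A projection commuting with lifts of the matrix units would then have limit trace $0$ or $1$ at $\tr\circ\pi$, contrary to \eqref{eq:gamma}. So $B$ has no finite dimensional representations, and $\pi_\tau(B)''$ is of type II$_1$ for every $\tau\in T(B)$.

Let $\eps>0$. For each $\tau$ there is therefore an order zero map $\psi\colon M_n\to B$ with $\tau(\psi(1))>1-\eps$. Lemma~\ref{lem:minimax} gives such maps $\psi_\alpha$ and weights with $\sum_\alpha t_\alpha\tau(\psi_\alpha(1))>1-\eps$ on $T(B)$. By \eqref{eq:gamma} there are orthogonal projections $p_\alpha\in B^\infty$, commuting with all the ranges, with $\tau(p_\alpha\psi_\alpha(1))=t_\alpha\tau(\psi_\alpha(1))$ for all limit traces. Then $\Psi=\sum_\alpha p_\alpha\psi_\alpha$ has order zero and $\tau(1-\Psi(1))<\eps$. As $\Psi(y)\Psi(y')=\Psi(yy')\Psi(1)$, Lemma~\ref{lem:diag} applies to the relations for unital matrix units.
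\end{proof}

\begin{lemma}\label{lem:average}
Let $(A,X)$ be amenable, $\F\subseteq A$ finite and $\eps>0$. There are weights $t_\alpha$, finite dimensional $C^*$-algebras $Q_\alpha$, u.c.p.\ maps $\theta_\alpha\colon A\to Q_\alpha$ and order zero maps $\psi_\alpha\colon Q_\alpha\to A$ with
\begin{equation}
 \sum_\alpha t_\alpha\sum_{x\in\F}\|\psi_\alpha\theta_\alpha(x)-x\|_{2,\tau}^2<\eps^2,\qquad\tau\in X.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:minimax}, it is enough to find one triple $(Q,\theta,\psi)$ for each $\tau\in X$. By \cite{Co76}, $\pi_\tau(\F)$ lies as close as we like in $\|\cdot\|_{2,\tau}$ to a unital finite dimensional subalgebra $Q\subseteq\pi_\tau(A)''$. Let $\theta$ be $\pi_\tau$ followed by the trace preserving expectation onto $Q$, and choose $\psi$ so that $\pi_\tau\circ\psi$ approximates the inclusion of $Q$.
\end{proof}

The next lemma is what exact algebras and amenable pairs have in common. Its point is that $\theta$ is independent of $\tau$, $n$ and $\phi$. We write $c^\tp$ for the transpose of a matrix $c$.

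\begin{lemma}\label{lem:model}
Suppose that $A$ is exact or that $(A,X)$ is amenable. Let $\F\subseteq A$ be finite and $\eps>0$. There are a finite dimensional $C^*$-algebra $Q$ and a u.c.p.\ map $\theta\colon A\to Q$ with the following property. For all $\tau\in X$, $n\in\N$ and c.p.c.\ maps $\phi\colon M_n\to A$, there is a positive functional $\omega$ on $Q\otimes M_n$ with
\begin{equation}
 |\omega(\theta(x)\otimes c)-\tau(x\phi(c^\tp))|\le\eps\|c\|,\qquad x\in\F,\ c\in M_n.
\end{equation}
\end{lemma}

\begin{proof}
Define $\omega_0$ on $A\otimes M_n$ by $\omega_0(x\otimes c)=\tau(x\phi(c^\tp))$. For $y=\sum_ix_i\otimes c_i$,
\begin{equation}
 \omega_0(y^*y)=\sum_{i,j}\tau\big(x_i^*x_j\,\phi(c_j^\tp(c_i^\tp)^*)\big)
\end{equation}
is the trace of a product of two positive matrices over $A$. So $\omega_0$ is positive, and $\|\omega_0\|\le1$.

If $A\subseteq\mathcal B(\mathcal H)$ is exact, there are u.c.p.\ maps $\theta\colon A\to Q$ and $\psi\colon Q\to\mathcal B(\mathcal H)$, with $Q$ a matrix algebra, such that $\|\psi\theta(x)-x\|\le\eps$ for $x\in\F$ (\cite[Theorem~3.9.1]{BO08}). Extend $\omega_0$ to a positive functional of the same norm on $\mathcal B(\mathcal H)\otimes M_n$, and compose it with $\psi\otimes\id$.

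If $(A,X)$ is amenable, apply Lemma~\ref{lem:average}. Put $Q=\bigoplus Q_\alpha$, $\theta=\bigoplus\theta_\alpha$ and $\psi=\sum t_\alpha\psi_\alpha$. By convexity, $\|\psi\theta(x)-x\|_{2,\tau}\le\eps$ for $x\in\F$ and $\tau\in X$. So $\omega=\omega_0\circ(\psi\otimes\id)$ works.
\end{proof}

\subsection{Real rank zero}\label{sec:rr0}

Let $B$ be a unital C$^*$-algebra of real rank zero. Its corners have real rank zero, its self-adjoint elements of finite spectrum are dense in the self-adjoint part, and its hereditary subalgebras have approximate units of projections (\cite{BP91}). Its Murray--von Neumann semigroup has the refinement property: any two finite decompositions of an element have a common refinement (\cite{Zh90} and \cite[Lemma~2.3]{AP96}).

Given $y\in B$ and $\eps>0$, take a projection $p$ far enough along an approximate unit of the hereditary subalgebra generated by $(|y|-\eps/2)_+$. Then $py^*yp$ is invertible in $pBp$, so there is a partial isometry $w\in B$ with
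\begin{equation}\label{eq:polar}
 \|y-yp\|\le\eps,\quad yp=w|yp|,\quad w^*w=p\in\overline{y^*By},\quad ww^*\in\overline{yBy^*}.
\end{equation}

\section{Divisibility of the unit and property \texorpdfstring{$\Gamma$}{Gamma}}\label{sec:main}

The first three subsections lead to real rank zero of $A^\infty$. The next two use the resulting projections to build central sequences, and the last two complete the proofs.

\begin{notation}\label{not:standing}
In Sections~\ref{sec:small}--\ref{sec:clt}, $(A,X)$ is a coarsely divisible pair, and either $A$ is exact or the pair is amenable. We fix $L\ge1$ and $I$ as in Definition~\ref{def:cd}. A \emph{symmetry} is a self-adjoint unitary.
\end{notation}

\subsection{A free group estimate}

We start with a statement about matrices alone. Its proof uses the familiar splitting of a free generator according to first letters, as in \cite[Proposition~1.1]{HP93}. It also uses \cite[Theorem~8.2]{HT05}: a finitely generated non-abelian free group $G$ has unitary representations $\pi_n\colon G\to M_n$, $n\in\N$, with $\|\pi_n(y)\|\to\|\lambda(y)\|$ for all $y\in\C G$, where $\lambda$ is the left regular representation.

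\begin{lemma}\label{lem:free}
Let $k\in\N$ and $0<t<1/2$. Let $Q$ be a finite dimensional $C^*$-algebra and $T=(T_{ij})\in M_k(Q)$ a contraction. For all sufficiently large $n$ there are unitaries $u_1,\dots,u_k\in M_n$ and a positive contraction $q\in M_n$ of rank at most $2tn$ such that
\begin{equation}\label{eq:free}
 \Big\|\sum_{i,j=1}^kT_{ij}\otimes u_iqu_j^*-t\sum_{i=1}^kT_{ii}\otimes1\Big\|\le3\sqrt k.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be free on $g_0,\dots,g_k$. Choose a continuous $f\colon\mathbb T\to[0,1]$ with Haar integral $t$, supported in a closed arc of measure $3t/2$. We first take $u_i=\lambda(g_i)$ and $q=f(\lambda(g_0))$ on $\ell^2(G)$.

For $1\le i\le k$, let $P_i^\pm$ be the projection onto the span of the reduced words beginning with $g_i^{\pm1}$. Then $u_i=P_i^+u_i+u_iP_i^-$ and $u_iP_i^-u_i^*=1-P_i^+$. Also $P_i^-\lambda(g_0^l)P_j^-=0$ for $l\ne0$, so $P_i^-qP_j^-=t\delta_{ij}P_i^-$.

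Write the row $U=(1\otimes u_i)_i$ as $U_++U_-$, where $U_+=(1\otimes P_i^+u_i)_i$ and $U_-=(1\otimes u_iP_i^-)_i$. The rows $U$ and $U_-$ have norm at most $\sqrt k$. The $P_i^+$ are orthogonal, so $\|U_+\|\le1$. Hence $U(T\otimes q)U^*$ is within $2\sqrt k$ of
\begin{equation}
 U_-(T\otimes q)U_-^*=t\sum_iT_{ii}\otimes(1-P_i^+).
\end{equation}
As $\|\sum_iT_{ii}\otimes P_i^+\|\le1$, the left side of \eqref{eq:free} is at most $2\sqrt k+t<3\sqrt k$.

The $\pi_n$ induce a unital $^*$-homomorphism $C^*_r(G)\to\prod M_n/\bigoplus M_n$. Tensoring it with $Q$ shows that \eqref{eq:free} holds for $u_i=\pi_n(g_i)$ and $q=f(\pi_n(g_0))$ when $n$ is large. Finally, $C_r^*(G)$ has a unique trace (\cite{Po75}). So the eigenvalue distribution of $\pi_n(g_0)$ tends to Haar measure, which gives the bound on the rank.
\end{proof}

\subsection{Elements of small rank}\label{sec:small}

The following proposition is the heart of the paper. The constant $c$ will be very small, and all that matters is that it does not depend on $x$. In the proof, the error $3\sqrt k$ from Lemma~\ref{lem:free} is incurred only on a corner whose trace is of order $1/k$.

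\begin{proposition}\label{prop:small}
For each $\delta\in(0,1)$ there is $c\in(0,1]$ with the following property. For every positive contraction $x\in A$ there is a positive contraction $b\in A$ such that
\begin{equation}\label{eq:small}
 d_\tau(b)\le\delta\quad\text{and}\quad\tau(xb)\ge c\,(\tau(x)-\delta),\qquad\tau\in X.
\end{equation}
\end{proposition}

\begin{proof}
Put $t=\delta/(6L)$. Choose $k\in I$ and then $\eps>0$ with
\begin{equation}\label{eq:constants}
 \frac{9L}{\sqrt k}\le\frac{t\delta}3\quad\text{and}\quad6k^2\eps\le\frac{t\delta}3,
\end{equation}
and set $c=t/k$. Let $y_1,\dots,y_k$ and $h$ be given by Lemma~\ref{lem:lift}, with tolerance $\delta/3$.

Now let $x\in A$ be a positive contraction and put $x_{ij}=y_i^*xy_j$. The matrix $(x_{ij})$ is a positive contraction on which $1_k\otimes h$ acts as a unit. Therefore
\begin{equation}\label{eq:xij}
 0\le(x_{ij})\le1_k\otimes h\quad\text{and}\quad\sum_i\tau(x_{ii})\ge\tau(x)-\frac\delta3,\qquad\tau\in X.
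\end{equation}
Apply Lemma~\ref{lem:model} to $\eps$ and the set consisting of $h$ and the $x_{ij}$, obtaining $\theta\colon A\to Q$. We have $0\le(\theta(x_{ij}))\le1_k\otimes\theta(h)$. So there is a positive contraction $T\in M_k(Q)$ with $\theta(x_{ij})=\theta(h)^{1/2}T_{ij}\theta(h)^{1/2}$.

Choose $n\in I$ large enough for Lemma~\ref{lem:free}, take $u_i$ and $q$ from that lemma, and put $c_{ij}=u_iqu_j^*$. The element inside the norm in \eqref{eq:free} is self-adjoint. Multiplying it on both sides by $\theta(h)^{1/2}\otimes1$ gives
\begin{equation}\label{eq:opineq}
 \sum_{i,j}\theta(x_{ij})\otimes c_{ij}\ \ge\ t\sum_i\theta(x_{ii})\otimes1-3\sqrt k\,\theta(h)\otimes1.
\end{equation}

We divide the unit a second time. Let $z_1,\dots,z_n$ and $h'$ be given by Lemma~\ref{lem:lift} for this $n$ and tolerance $\eps$. Let $z\in M_{1,n}(A)$ be the row $(z_1,\dots,z_n)$, and define a c.p.c.\ map $\phi\colon M_n\to A$ by $\phi(y)=zyz^*$. Thus $\tau(\phi(1))\ge1-\eps$ for $\tau\in X$. The matrices $v_j=(q^{1/2}u_j^*)^\tp$ satisfy $v_jv_i^*=c_{ij}^\tp$. Define
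\begin{equation}
 V=\frac1{\sqrt k}\sum_{j=1}^ky_jzv_j\in M_{1,n}(A),\qquad b=VV^*=\frac1k\sum_{i,j}y_j\phi(c_{ij}^\tp)y_i^*.
\end{equation}
The row $(y_j)_j$ has norm at most $1$ and the column $(zv_j)_j$ has norm at most $\sqrt k$. So $b$ is a positive contraction.

Fix $\tau\in X$. Let $s\in M_n$ be the support projection of $q^\tp$, and let $P\in\pi_\tau(A)''$ be the spectral projection of $\pi_\tau(h')$ at $1$. We have $v_js=v_j$ and $\pi_\tau(z_l)P=\pi_\tau(z_l)$. Hence the right support of $\pi_\tau(V)$ lies under $s\otimes P$, and
\begin{equation}
 d_\tau(b)\le\operatorname{rank}(s)\,\tau(h')\le2tn\cdot\frac{3L}n=\delta.
\end{equation}
Finally, let $\omega$ be the functional given by Lemma~\ref{lem:model} for $\tau$ and $\phi$. Applying it to \eqref{eq:opineq} and using \eqref{eq:xij}, we get
\begin{equation}
\begin{split}
 k\tau(xb)&=\sum_{i,j}\tau(x_{ij}\phi(c_{ij}^\tp))\\
 &\ge t\sum_i\tau(x_{ii}\phi(1))-3\sqrt k\,\tau(h\phi(1))-(k^2+k+3\sqrt k)\eps\\
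 &\ge t\Big(\tau(x)-\frac\delta3\Big)-\frac{9L}{\sqrt k}-6k^2\eps.
\end{split}
\end{equation}
By \eqref{eq:constants}, this is at least $t(\tau(x)-\delta)$.
\end{proof}

\subsection{The minimality argument}

For $a\in A$ self-adjoint and $\tau\in X$, let $\mu_{a,\tau}$ be the spectral distribution of $a$ with respect to $\tau$, and put
\begin{equation}
 \kappa(a)=\sup_{\tau\in X}\mu_{a,\tau}(\{0\}).
\end{equation}
The measure of a closed set is upper semicontinuous in $\tau$. By compactness of $X$, the supremum is attained, and $\sup_\tau\mu_{a,\tau}([-s,s])$ decreases to $\kappa(a)$ as $s\downarrow0$.

We aim to make $\kappa$ small by a small perturbation. If $a$ nearly minimises $\kappa$, the kernel of $a+\eps b$ must nearly fill the approximate kernel of $a$ in some trace. Proposition~\ref{prop:small} provides a $b$ for which this cannot happen.

\begin{lemma}\label{lem:kernel}
For every self-adjoint $a_0\in A$ and $\eta>0$,
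\begin{equation}
 \inf\{\kappa(a):a=a^*\in A,\ \|a-a_0\|<\eta\}=0.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the infimum is $3\delta>0$. Take $c$ from Proposition~\ref{prop:small} and put $\rho=(c\delta)^2/64$. Choose a self-adjoint $a$ with $\|a-a_0\|<\eta$, and $s>0$, such that
\begin{equation}\label{eq:nearmin}
 \mu_{a,\tau}([-s,s])\le3\delta+\rho,\qquad\tau\in X.
\end{equation}
Choose $\eps>0$ with $\eps^2\le\rho s^2$ and $\|a-a_0\|+\eps<\eta$. Let $x=f(a)$, where $f\colon\mathbb R\to[0,1]$ is continuous, $f(0)=1$, and $f$ vanishes outside $[-\eps c\delta/2,\eps c\delta/2]$. Let $b$ be given by Proposition~\ref{prop:small} for $x^2$, and put $a'=a+\eps b$.

By the definition of $\delta$, there is $\tau\in X$ with $\mu_{a',\tau}(\{0\})\ge3\delta$. We work in $\pi_\tau(A)''$ and suppress $\pi_\tau$. Let $r$ be the kernel projection of $a'$, so that $\tau(r)\ge3\delta$. Let $p$ be the spectral projection of $a$ for $[-s,s]$.

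The kernel of $a$ contains the intersection of the kernels of $a'$ and $b$. Hence $\tau(x^2)\ge\tau(r)-d_\tau(b)\ge2\delta$, and \eqref{eq:small} gives $\tau(xbx)\ge c\delta$. Since $\|xa\|\le\eps c\delta/2$, we obtain
\begin{equation}\label{eq:lower}
 \tau(xa'x)\ge\eps c\delta/2.
\end{equation}

On the other hand, $ar=-\eps br$, so $\|(1-p)r\|\le\eps/s$ and $\tau((1-p)r)\le\rho$. Together with \eqref{eq:nearmin} this gives
\begin{equation}
 \|(1-r)p\|_{2,\tau}^2=\tau(p)-\tau(r)+\tau((1-p)r)\le2\rho.
\end{equation}
Now $a'=a'(1-r)$, $x=px$ and $\|xa'\|\le2\eps$. Therefore
\begin{equation}
 \tau(xa'x)=\tau(xa'(1-r)px)\le2\eps\sqrt{2\rho}<\eps c\delta/2,
\end{equation}
contradicting \eqref{eq:lower}.
\end{proof}

\begin{proposition}\label{prop:rr0}
$A^\infty$ has real rank zero.
\end{proposition}

\begin{proof}
Let $a\in A^\infty$ be represented by self-adjoint elements $a_j$, and let $\eta>0$. By Lemma~\ref{lem:kernel} there are self-adjoint $a_j'$ within $\eta$ of $a_j$, and $s_j>0$, with $\mu_{a_j',\tau}([-s_j,s_j])<1/j$ for all $\tau\in X$. Let $f_j$ be the continuous function which agrees with the sign function outside $(-s_j,s_j)$ and is linear on that interval. Then $(f_j(a'_j))_j$ represents a symmetry $v\in A^\infty$. It commutes with the class $a'$ of $(a_j')_j$, and $a'v\ge0$. So $(a'+\eta v)^2\ge\eta^2$. Thus $a'+\eta v$ is an invertible self-adjoint element within $2\eta$ of $a$.
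\end{proof}

\subsection{Orthogonal symmetries}

Refinement now spreads divisibility from the unit to every projection. The semigroup computation below goes back to Wehrung (\cite{We92}).

\begin{lemma}\label{lem:divide}
For every non-zero projection $p\in A^\infty$ and $m\in\N$ there is a unital embedding $M_m\to pA^\infty p$.
\end{lemma}

\begin{proof}
Let $n\in I$, and take $e$, $\eta$, $y_i$ and $h$ as in \eqref{eq:cd}. By Proposition~\ref{prop:rr0}, the hereditary subalgebra generated by $(e-\eta)_+$ contains a projection $e'$ such that $\sum_iy_ie'y_i^*$ is invertible. Then $e'\le h$, and $[p]\le[1]\le n[e']$ in the Murray--von Neumann semigroup.

By refinement, $[p]=\sum_{i=1}^na_i$ with $a_i+a_i'=[e']$ for some $a_i'$. A common refinement of these $n$ decompositions of $[e']$ has the form $[e']=\sum_Jc_J$, where $J$ runs over the subsets of $\{1,\dots,n\}$ and $a_i=\sum_{J\ni i}c_J$. Thus $[p]=\sum_J|J|c_J$. Dividing each $|J|$ by $m$ with remainder gives $[p]=md+d'$ with $d'\le m[e']$.

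So there is a $^*$-homomorphism $\sigma\colon M_m\to pA^\infty p$ with $\tau(p-\sigma(1))\le mL/n$ for all $\tau\in X^\infty$. As $n$ can be arbitrarily large, Lemma~\ref{lem:diag} completes the proof.
\end{proof}

\begin{lemma}\label{lem:symmetry}
Let $D\subseteq A^\infty$ be a unital finite dimensional subalgebra and let $S\subseteq A^\infty$ be separable. Then $A^\infty\cap D'$ contains a unital copy of every matrix algebra. It also contains a symmetry $v$ with $\tau(xv)=0$ for all $x\in S$ and $\tau\in X^\infty$.
\end{lemma}

\begin{proof}
We first find a symmetry with the trace property in an arbitrary corner $pA^\infty p$. By Lemma~\ref{lem:diag}, it suffices to achieve $|\tau(xv)|\le\eps$ for $x$ in a finite set $\F$ of self-adjoint elements. Apply real rank zero to one element of $\F$ at a time, within the corners already constructed. This gives a partition $p=\sum_ip_i$ and scalars $\lambda_i(x)$ with $\|p_ixp_i-\lambda_i(x)p_i\|\le\eps$ for $x\in\F$. By Lemma~\ref{lem:divide}, each $p_iA^\infty p_i$ contains a symmetry $v_i$ on which all traces vanish. For $v=\sum_iv_i$ we have
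\begin{equation}
 |\tau(xv)|\le\sum_i\big|\tau\big((p_ixp_i-\lambda_i(x)p_i)v_i\big)\big|\le\eps\sum_i\tau(p_i)\le\eps.
\end{equation}

Now let $e^l_{ij}$ be matrix units for $D$. The map $(y_l)_l\mapsto\sum_{l,i}e^l_{i1}y_le^l_{1i}$ is a unital embedding of $\bigoplus_le_{11}^lA^\infty e_{11}^l$ into $A^\infty\cap D'$. So the first claim follows from Lemma~\ref{lem:divide}. The second follows from the previous paragraph, applied to the projection $e_{11}^l$ and the set $\bigcup_ie^l_{1i}Se^l_{i1}$.
\end{proof}

Call unitaries $u_1,\dots,u_N\in A^\infty$ \emph{successively orthogonal over $S$} if $\tau(yu_\alpha)=0$ for all $\alpha$, all $\tau\in X^\infty$ and all $y\in C^*(1,S,u_1,\dots,u_{\alpha-1})$. Such unitaries behave like martingale differences.

\begin{lemma}\label{lem:moments}
Let $u_1,\dots,u_N$ be successively orthogonal over $S$, let $t_\alpha$ be weights, and put $Z=\sum_\alpha t_\alpha^{1/2}u_\alpha$. For $\tau\in X^\infty$ and $x,y\in C^*(1,S)$,
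\begin{equation}
 \tau(xZyZ^*)=\sum_\alpha t_\alpha\tau(xu_\alpha yu_\alpha^*)\quad\text{and}\quad\tau((Z^*Z)^2)\le3.
\end{equation}
\end{lemma}

\begin{proof}
In each cross term of $\tau(xZyZ^*)$ the later unitary occurs once, so the term vanishes.

Let $Z_\alpha$ and $s_\alpha$ be the partial sums of $Z$ and of the weights, so that $\|Z_\alpha\|_{2,\tau}^2=s_\alpha$. Expand $\tau((Z_\alpha^*Z_\alpha)^2)$ using $Z_\alpha=Z_{\alpha-1}+t_\alpha^{1/2}u_\alpha$. The terms with one or three factors from $\{u_\alpha,u_\alpha^*\}$ vanish, since in the latter case two of the factors cancel. The six terms with two such factors have modulus at most $t_\alpha s_{\alpha-1}$. So the fourth moment increases by at most $6t_\alpha s_{\alpha-1}+t_\alpha^2\le3s_\alpha^2-3s_{\alpha-1}^2$.
\end{proof}

\subsection{The central limit argument}\label{sec:clt}

In this subsection the pair $(A,X)$ is amenable. Lemma~\ref{lem:average} approximates a finite set only on average over the index $\alpha$. Successive orthogonality lets us realise that average by a single element.

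\begin{lemma}\label{lem:findim}
Let $\F\subseteq A$ be finite and $\eps>0$. There are weights $t_\alpha$ and unital finite dimensional subalgebras $D_\alpha\subseteq A^\infty$ such that, for any contractions $v_\alpha\in A^\infty\cap D_\alpha'$,
\begin{equation}\label{eq:findim}
 \sum_\alpha t_\alpha\|[v_\alpha,x]\|_{2,\tau}^2\le\eps^2,\qquad x\in\F,\ \tau\in X^\infty.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\F$ consists of contractions and contains $1$. Apply Lemma~\ref{lem:average} with tolerance $\eta=\eps/6$. Fix $\alpha$ and omit it from the notation.

Let $e_{ij}^l$ be matrix units for $Q$. Choose a projection $p_l$ in the hereditary subalgebra of $A^\infty$ generated by $\psi(e_{11}^l)$ with $\|(1-p_l)\psi(e^l_{11})\|\le\eta$. The formula $\sigma(e_{ij}^l)=\hat\psi(e_{i1}^l)p_l\hat\psi(e_{1j}^l)$ defines a $^*$-homomorphism $\sigma\colon Q\to A^\infty$. It satisfies $\sigma(y)=\hat\psi(y)\sigma(1)$ and $\|(1-\sigma(1))\psi(1)\|\le\eta$. For a contraction $y\in Q$ it follows that
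\begin{equation}
 \|\sigma(y)-\psi(y)\|_{2,\tau}\le\|\sigma(1)-\psi(1)\|_{2,\tau}\le\|1-\psi\theta(1)\|_{2,\tau}+\eta.
\end{equation}

Put $D_\alpha=\sigma_\alpha(Q_\alpha)+\C1$. For $x\in\F$ we obtain $\sum_\alpha t_\alpha\|x-\sigma_\alpha\theta_\alpha(x)\|^2_{2,\tau}\le9\eta^2$. This gives \eqref{eq:findim}, because $\|[v_\alpha,x]\|_{2,\tau}\le2\|x-\sigma_\alpha\theta_\alpha(x)\|_{2,\tau}$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $S\subseteq A^\infty$ be separable and $s>0$. There is a unitary $U\in A^\infty\cap S'$ such that, for all $x\in S$, $l\in\mathbb Z$ and $\tau\in X^\infty$,
\begin{equation}\label{eq:step}
 \Big|\tau(xU^l)-\Big(1-\frac{l^2s^2}2\Big)\tau(x)\Big|\le\frac{|l|^3s^3}2\|x\|.
\end{equation}
\end{lemma}

\begin{proof}
First let $\F\subseteq A$ be finite and $\eps>0$. Take $t_\alpha$ and $D_\alpha$ from Lemma~\ref{lem:findim}, with tolerance $\eps/2$. By Lemma~\ref{lem:symmetry} we can choose symmetries $v_\alpha\in A^\infty\cap D_\alpha'$ which are successively orthogonal over $\F$. Put $Z=\sum_\alpha t_\alpha^{1/2}v_\alpha$.

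For $x\in\F$ and $\tau\in X^\infty$ we have $\tau(xZ)=0$. Lemma~\ref{lem:moments} gives $\tau(xZ^2)=\tau(x)$, $\tau(Z^4)\le3$ and
\begin{equation}
 \|[Z,x]\|_{2,\tau}^2=\sum_\alpha t_\alpha\|[v_\alpha,x]\|_{2,\tau}^2\le\eps^2/4.
\end{equation}
By \eqref{eq:limsup}, a late enough term $z\in A$ of a self-adjoint sequence representing $Z$ satisfies, for all $x\in\F$ and $\tau\in X$,
\begin{equation}\label{eq:z}
 |\tau(xz)|\le\eps,\quad|\tau(xz^2)-\tau(x)|\le\eps,\quad\tau(z^4)\le4,\quad\|[z,x]\|_{2,\tau}\le\eps.
\end{equation}

Now let $(x^{(i)})_i$ be dense in $S$, and represent $x^{(i)}$ by a sequence $(x_j^{(i)})_j$ with $\|x^{(i)}_j\|\le\|x^{(i)}\|$. Let $z_j$ satisfy \eqref{eq:z} for $\F=\{x_j^{(i)}:i\le j\}$ and $\eps=1/j$. The $z_j$ need not be uniformly bounded, but $(\exp(isz_j))_j$ represents a unitary $U$. It commutes with $S$, since $\|[\exp(isz),x]\|_{2,\tau}\le s\|[z,x]\|_{2,\tau}$. Finally, \eqref{eq:step} follows from \eqref{eq:z}, the bound $\tau(|z_j|^3)\le4^{3/4}<3$, and the inequality $|e^{iy}-1-iy+y^2/2|\le|y|^3/6$ for real $y$.
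\end{proof}

\begin{theorem}\label{thm:pair}
Every amenable coarsely divisible pair $(A,X)$ has property $\Gamma$ and is McDuff.
\end{theorem}

\begin{proof}
Let $S\subseteq A^\infty$ be a separable unital subalgebra and $s>0$. Choose $U_1,U_2,\dots$ inductively, applying Lemma~\ref{lem:step} to $C^*(S,U_1,\dots,U_{j-1})$ to obtain $U_j$. Put $W_j=U_1\cdots U_j$. These unitaries commute with each other and with $S$. For a contraction $x\in S$, $\tau\in X^\infty$ and $0<|l|\le1/s$, \eqref{eq:step} gives
\begin{equation}
 |\tau(xW_j^l)|\le\Big(1-\frac{l^2s^2}2\Big)|\tau(xW_{j-1}^l)|+\frac{|l|^3s^3}2.
\end{equation}
Hence $|\tau(xW_j^l)|\le(1-s^2/2)^j+|l|s$.

Take $s$ small and then $j$ large. Lemma~\ref{lem:diag} gives a unitary $W\in A^\infty\cap S'$ with $\tau(xW^l)=0$ for all $x\in S$, $l\ne0$ and $\tau\in X^\infty$. Thus $\tau(xf(W))=\tau(x)\int_{\mathbb T}f$ for $f\in C(\mathbb T)$. Approximate the indicator functions of $k$ equal arcs partitioning $\mathbb T$ by continuous functions in $L^2(\mathbb T)$, and apply Lemma~\ref{lem:diag} again. We get projections $p_1,\dots,p_k\in A^\infty\cap S'$ with sum $1$ satisfying \eqref{eq:gamma}. This proves property $\Gamma$, relative to any separable subset of $A^\infty$.

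For the McDuff property, fix $m\in\N$, a finite set $\F\subseteq A$ and $\eps>0$. Take $t_\alpha$ and $D_\alpha$ from Lemma~\ref{lem:findim}, and unital embeddings $\sigma_\alpha\colon M_m\to A^\infty\cap D_\alpha'$ from Lemma~\ref{lem:symmetry}. Let $S$ be generated by $\F$ and the ranges of the $\sigma_\alpha$. By the first part there are projections $p_\alpha\in A^\infty\cap S'$ with sum $1$ and $\tau(p_\alpha y)=t_\alpha\tau(y)$ for $y\in S$. Then $\sigma=\sum_\alpha p_\alpha\sigma_\alpha$ is a unital embedding of $M_m$, and
\begin{equation}
 \|[\sigma(y),x]\|_{2,\tau}^2=\sum_\alpha t_\alpha\|[\sigma_\alpha(y),x]\|_{2,\tau}^2\le\eps^2
\end{equation}
for all contractions $y\in M_m$, $x\in\F$ and $\tau\in X^\infty$. Lemma~\ref{lem:diag} finishes the proof.
\end{proof}

\subsection{Nuclear algebras and \texorpdfstring{W$^*$}{W*}-bundles}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:pair}, with $X=T(A)$, shows that (iv) implies both (i) and (ii). Clearly (ii) implies (iii), and (i) implies (iii) by Lemma~\ref{lem:easy}. If (iii) holds, the image of a minimal projection of $M_n$ gives (iv) with $L=1$.
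\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) A unital $^*$-homomorphism $B\to A$ induces one from $B^\infty$ to $A^\infty$. By Lemma~\ref{lem:easy}, $A$ satisfies (iii).

(b) For each $d$, the late stages of the system have no non-zero representations of dimension at most $d$. Otherwise, by compactness, $A$ would have one. So their matrix sizes exceed $d$, and there is a $^*$-homomorphism $\sigma\colon M_n\to A$ with $\tau(1-\sigma(1))\le n/d$ for all $\tau\in T(A)$. This gives (iii).

(c) Quasitraces on $A$ are traces (\cite{Ha14}). So there is $r\in\N$ such that positive elements $a,b\in A\otimes\mathcal K$ satisfy $a\precsim b$ whenever $d_\tau(a)+r<d_\tau(b)$ for all $\tau\in T(A)$. Thiel's theorem (\cite{Th26}) says that, for a simple unital infinite dimensional algebra, every strictly positive continuous affine function on $T(A)$ is a uniform limit of functions $\tau\mapsto d_\tau(a)$. For $n>r+2$ we can therefore choose $a$ with
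\begin{equation}
 \frac{r+1}n<d_\tau(a)<\frac{r+2}n,\qquad\tau\in T(A).
\end{equation}
Then $1\precsim a^{\oplus n}$ and $a\precsim1^{\oplus m}$, where $m=r+1$. Passing to an element equivalent to $(a-\eta)_+$ for small $\eta$, we get a positive $a'\in M_m(A)$ with $a'\precsim a$ and $1\precsim(a')^{\oplus n}$. Let $e\in A$ be the sum of its diagonal entries. Then $a'\precsim e^{\oplus m}$ and $d_\tau(e)\le md_\tau(a')$. So (iv) holds at $mn$, with $L=m^2(r+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
A trivial bundle contains $\R$ as the constant sections, and $\R$ contains every matrix algebra unitally. Suppose conversely that $\M^\infty$ contains every matrix algebra unitally.

Let $E\colon\M\to C(K)$ be the conditional expectation of the bundle. Let $X$ be the set of traces $\tau=\mu\circ E$, where $\mu$ is a probability measure on $K$. By separability, $\pi_\tau(\M)''$ is the direct integral of the fibres with respect to $\mu$, so it is injective (\cite{Co76}). Thus $(\M,X)$ is amenable and coarsely divisible, and it is McDuff by Theorem~\ref{thm:pair}. A separable McDuff W$^*$-bundle with fibres $\R$ is trivial by \cite[Theorem~15]{Oz13}.
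\end{proof}

\subsection{Comparison for exact algebras}

Let $A$ be as in Theorem~\ref{thm:exact} and let $X=T(A)$. Everything before Section~\ref{sec:clt} applies to this pair. We compare projections by repeatedly matching a piece of definite size.

\begin{lemma}\label{lem:overlap}
Let $\delta\in(0,1)$, and let $a,b\in A$ be positive contractions with $\tau(a)\le\tau(b)+\delta^2/4$ for all $\tau\in T(A)$. There is a contraction $y\in A$ such that $\tau(byay^*)\ge\delta^4/3600$ for all $\tau\in T(A)$ with $\tau(a)\ge\delta$.
\end{lemma}

\begin{proof}
We may assume that the compact convex set $X_\delta=\{\tau\in T(A):\tau(a)\ge\delta\}$ is non-empty. Let $\tau\in X_\delta$, and let $E$ be the centre-valued trace of $\pi_\tau(A)''$. Every normal tracial state of this algebra gives a trace on $A$, so $E(a)\le E(b)+\delta^2/4$. Hence
\begin{equation}
 \tau(bE(a))\ge\tau(E(a)^2)-\delta^2/4>\delta^2/2.
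\end{equation}
Dixmier's averaging theorem and Kaplansky's density theorem give a unitary $w\in A$ with $\tau(bwaw^*)>\delta^2/2$. By Lemma~\ref{lem:minimax}, there are unitaries $w_\alpha\in A$ and weights with $\sum_\alpha t_\alpha\tau(bw_\alpha aw_\alpha^*)>\delta^2/2$ on $X_\delta$.

Choose a self-adjoint element of $A^\infty$ with finite spectrum within $\delta^2/8$ of $a$. Lemma~\ref{lem:symmetry} gives symmetries $v_\alpha$ which commute with it and are successively orthogonal over the set consisting of $a$, $b$ and all the $w_\beta$. Then $\|v_\alpha av_\alpha-a\|\le\delta^2/4$, and the $w_\alpha v_\alpha$ are successively orthogonal over $\{a,b\}$. Apply Lemma~\ref{lem:moments} to $\sum_\alpha t_\alpha^{1/2}w_\alpha v_\alpha$ and take a late term $z\in A$ of a representing sequence. We obtain
\begin{equation}
 \tau(bzaz^*)\ge\delta^2/5\quad\text{and}\quad\tau(|z|^4)\le4,\qquad\tau\in X_\delta.
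\end{equation}
Let $C=20/\delta$ and $z'=zf(|z|)$, where $f(s)=C/\max(s,C)$. Then $\|z'\|\le C$, and $\|z-z'\|_{2,\tau}\le2/C$ on $X_\delta$. Hence $\|b^{1/2}z'a^{1/2}\|_{2,\tau}\ge\delta/\sqrt5-\delta/10\ge\delta/3$ on $X_\delta$, and $y=z'/C$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We begin with (b), where only sufficiency needs proof. Suppose $\tau(p)\le\tau(q)$ on $X^\infty$. Fix $\delta\in(0,1)$ and put $c=\delta^4/7200$. By \eqref{eq:limsup}, Lemma~\ref{lem:overlap} applies in all late coordinates of positive contractive lifts of $p$ and $q$. This gives a contraction $y\in qA^\infty p$ with $\tau(y^*y)\ge2c$ for every $\tau\in X^\infty$ with $\tau(p)>\delta$. By \eqref{eq:polar}, with $\eps^2=c$, there is a partial isometry $w\in qA^\infty p$ with $\tau(w^*w)\ge c$ for these $\tau$.

The projections $p-w^*w$ and $q-ww^*$ again satisfy the hypothesis, so we can repeat this step. After more than $1/c$ steps, the sum of the partial isometries is a partial isometry $w\in qA^\infty p$ with $\tau(p-w^*w)\le\delta$ for all $\tau\in X^\infty$. Lemma~\ref{lem:diag} now gives $p\precsim q$.

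For (a), real rank zero is Proposition~\ref{prop:rr0}. By (b) and faithfulness of $X^\infty$, equivalent projections have equivalent complements. So, for any $y\in A^\infty$, the partial isometry in \eqref{eq:polar} extends to a unitary $u$. The element $u(|yp|+\eps)$ is invertible and within $2\eps$ of $y$.

If (c) fails, there are $\sigma\in T(A^\infty)$ and a positive contraction $a$ with $\sup_{X^\infty}\tau(a)<\sigma(a)$. By real rank zero, we may assume that for some integers $0\le l\le m$ the spectrum of $a$ consists of multiples of $1/m$ and $\sup_{X^\infty}\tau(a)\le l/m<\sigma(a)$. Lemma~\ref{lem:divide} gives projections $p$ and $q$ which agree with $a$ and $(l/m)1$, respectively, on every trace of $A^\infty$. By (b), $p\precsim q$. Hence $\sigma(a)\le l/m$, a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

For Theorem~\ref{thm:example}, we build vector bundles whose endomorphisms are all nearly diagonal at some point. Such bundles can have many block projections but no approximate matrix units.

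Consider triples $(Y,V,W)$, where $Y$ is a finite product of complex projective spaces, $V$ is a Hermitian vector bundle over $Y$, and $W=L_1\oplus\dots\oplus L_w\subseteq V$ is an orthogonal sum of specified line bundles. Put $O(W)=\bigoplus_{i\ne j}\Hom(L_i,L_j)$. Call the triple \emph{tight} if $O(W)$ has rank $\dim_\C Y$ and non-zero Euler class. In that case every continuous section of $O(W)$ has a zero.

The \emph{double} of $(Y,V,W)$ has base $Y'=Y\times Y\times\C P^{2w^2}$ and bundles
\begin{equation}
 V'=\pi_1^*V\oplus(\pi_2^*V\otimes H),\qquad W'=\pi_1^*W\oplus(\pi_2^*W\otimes H).
\end{equation}
Here $\pi_1,\pi_2$ are the projections onto $Y$, and $H$ is the tautological line bundle of the last factor.

\begin{lemma}\label{lem:tight}
The double of a tight triple is tight.
\end{lemma}

\begin{proof}
Let $N=\Hom(\pi_1^*W,\pi_2^*W)\otimes H$. Then $O(W')=\pi_1^*O(W)\oplus\pi_2^*O(W)\oplus N\oplus N^*$, which has the required rank. The Euler class of the first two summands is pulled back from a non-zero class $\xi$ of top degree on $Y\times Y$. It annihilates every class of positive degree coming from $Y\times Y$. Modulo the ideal generated by such classes, the Euler class of $N\oplus N^*$ is $\pm c_1(H)^{2w^2}$. So the Euler class of $O(W')$ is $\pm\xi\times c_1(H)^{2w^2}\ne0$.
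\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Start with the tight triple in which $Y_1$ is a point and $V_1=W_1=\C$. Given $(Y_r,V_r,W_r)$ and a point $y_r\in Y_r$, take the double $r+10$ times, and then add to the ambient bundle the trivial bundle with fibre $(V_r)_{y_r}$. This gives a tight triple $(Y_{r+1},V_{r+1},W_{r+1})$. With $m_r=2^{r+10}$, there are coordinate projections $\pi_i\colon Y_{r+1}\to Y_r$ and line bundles $H_i$ such that
\begin{equation}\label{eq:blocks}
 V_{r+1}=\bigoplus_{i=1}^{m_r}(\pi_i^*V_r\otimes H_i)\oplus(V_r)_{y_r}.
\end{equation}
Let $A_r$ be the algebra of continuous endomorphisms of $V_r$. Let $A$ be the inductive limit under the unital embeddings $a\mapsto\bigoplus_i(\pi_i^*a\otimes1)\oplus a(y_r)$.

We choose the points so that, for each $r$, the images of the $y_s$ with $s\ge r$ under composites of the maps $\pi_1$ are dense in $Y_r$. A non-zero element of $A_r$ then vanishes nowhere at some later stage, so $A$ is simple.

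The $m_r+1$ projections onto the summands in \eqref{eq:blocks} commute with the image of $A_r$. They have equal rank, so every trace of $A$ takes the value $1/(m_r+1)$ on each of them. Grouping them into $k$ sets of nearly equal size, for each $r$, produces the required $p_1,\dots,p_k\in A^\infty\cap A'$.

Suppose $A$ had uniform property $\Gamma$. By Lemma~\ref{lem:easy}, $M_2$ embeds unitally into $A^\infty$. So for some $r$ there is a contraction $v\in A_r$ with
\begin{equation}\label{eq:v}
 \|v^2\|_{2,\tau}<0.01\quad\text{and}\quad\tau(v^*v)>0.49,\qquad\tau\in T(A).
\end{equation}
By tightness there is $y\in Y_r$ such that $d=Pv(y)P$ is diagonal, and hence normal, where $P$ is the projection onto $(W_r)_y$.

Put $\gamma=2^{-10}$, so that $\prod_sm_s/(m_s+1)\ge1-\gamma$. Then $\tr(P)\ge1-\gamma$, and so $\|v(y)-d\|_2^2\le2\gamma$ for the normalised trace. Define $y^{(r)}=y$, and inductively choose $y^{(s+1)}\in Y_{s+1}$ with $\pi_i(y^{(s+1)})=y^{(s)}$ for all $i$. A limit point of the normalised traces at these points is a trace on $A$ whose restriction to $A_r$ dominates $(1-\gamma)\tr\circ\mathrm{ev}_y$. So \eqref{eq:v} gives $\|v(y)^2\|_2<0.02$ and $\|v(y)\|_2^2>0.48$. It follows that $\|d^2\|_2<0.12$ and $\|d\|_2^2>0.4$. This is impossible, since a normal matrix satisfies $\|d^2\|_2\ge\|d\|_2^2$.
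\end{proof}

\begin{remark}\label{rem:nuclear}
Theorem~\ref{thm:main} fails for exact algebras, even if all the fibres have property $\Gamma$. Let $B=A\otimes C^*_r(\mathbb F_2)$, with $A$ as above. By Powers' averaging (\cite{Po75}), the traces of $B$ are the $\tau\otimes\tr$ with $\tau\in T(A)$. Its fibres at extremal traces are thus $\R\,\overline\otimes\,L(\mathbb F_2)$, and the second tensor factor shows that $B$ satisfies (iii). However, the conjugation representation of $\mathbb F_2$ on $\ell^2(\mathbb F_2\setminus\{1\})$ has spectral gap (\cite{MvN43}), and every multiple of it has the same gap. So an element of $B^\infty$ commuting with $1\otimes C^*_r(\mathbb F_2)$ lies in $A^\infty$. Uniform property $\Gamma$ for $B$ would therefore imply it for $A$.
\end{remark}

\begin{remark}\label{rem:exact}
Theorem~\ref{thm:exact} fails without exactness. Let $A$ be the full unital free product of the CAR algebra $M_{2^\infty}$ and $C[-1,1]$, and let $a$ be the identity function on $[-1,1]$. Clearly $A$ satisfies (iv). If $A^\infty$ had real rank zero, $a$ would be within $1/2$ of an invertible self-adjoint element. Passing to a late coordinate, we would get a self-adjoint contraction $g\in A$ with $\inf_{\tau\in T(A)}\|a-g\|_{2,\tau}>0$. After a small perturbation, $g\in C^*(a,M_{2^j})$ for some $j$. Each self-adjoint contraction $y\in M_{2^j}$ defines a $^*$-homomorphism $\pi_y\colon A\to M_{2^\infty}$ fixing $M_{2^\infty}$ and sending $a$ to $y$. Brouwer's fixed point theorem gives $y$ with $\pi_y(g)=y$. Then $\|a-g\|_{2,\tr\circ\pi_y}=0$, a contradiction.
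\end{remark}

\end{document}
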